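# Reconstruction of a graph from unlabeled noisy copies beyond the last-matching threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that $m$ independently corrupted and relabeled copies of a random parent graph on $n$ vertices are observed. Existing methods estimate the parent by aligning the copies, and the last-matching principle shows that at low correlation alignment fails for every $m$. We show that the parent can still be reconstructed, and determine how many copies this takes. For Gaussian graphs and Erdős–Rényi graphs of fixed density, let $\theta=n^{-\Theta(1)}$ be the squared correlation between a copy and the parent. Above the threshold for matching one copy to a known parent, reconstruction is possible if and only if $m\theta\to\infty$, as if the labels were given. Below it, the number of copies needed is $\theta^{-(2+o(1))\log n/\log\log n}$. With a smaller constant in the exponent, no estimate correlates with the parent. With a larger one, a spectral algorithm recovers every edge in time almost linear in its input. At constant average degree, almost all edges can be reconstructed in polynomial time for every fixed retention probability.

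## I. Introduction

A collection of correlated networks is often of interest because of the one network behind it. Brain scans of different subjects, or anonymized records of one population, can be modeled as noisy copies of a common parent graph, each with its own vertex labels. The usual way to estimate the parent is to align the copies and average them [JLK21, MS24].

Additional copies make alignment easier, but only up to a point. By the last-matching principle of Ameen and Hajek [AH26], even if all copies but one are aligned, the remaining copy must be matched to their aggregate. As $m$ grows, the aggregate approaches the parent. So if one copy cannot be matched to a known parent, alignment fails however many copies are observed. We call the correlation at which this happens the *last-matching threshold*. It leaves open the problem that motivates alignment: *Can the parent be reconstructed from copies that cannot be aligned, and how many copies are needed?*

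This paper answers the question for Gaussian and dense Erdős–Rényi graphs. Reconstruction remains possible, but its cost changes abruptly at the last-matching threshold, from about $n/\log n$ copies to
$$\exp\Big((2+o(1))\frac{\log^2 n}{\log\log n}\Big).$$

The exponent comes from counting. Below the threshold, $m$ copies reveal little beyond the counts of subgraphs with at most $d=\log m/\log(1/\theta)$ edges. There are $d^{(1+o(1))d}$ such counts, and this reaches the number of vertex pairs when $d\approx 2\log n/\log\log n$. We prove that larger subgraphs contribute negligible information all the way up to the threshold. We also prove that the small ones determine the parent, stably, as soon as they are numerous enough.

### A. Related work

*Graph alignment.* The sharp threshold for two Gaussian graphs is due to Ganassali [Gan22] and to Wu, Xu and Yu [WXY22], who also treat dense Erdős–Rényi graphs. For fixed $m$, Vassaux and Massoulié [VM25] found the Gaussian threshold and a converse at constant degree, and [AH26] gives converses in a range of Erdős–Rényi regimes. Even and Ganassali [EG25] let $m$ grow and showed that the Gaussian threshold stops improving at $\rho\asymp\log n/n$. Polynomial-time methods for sparse graphs, such as [MWXY23], require the squared correlation to exceed Otter's constant $0.338\ldots$

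*Reconstruction of the parent.* Josephs, Li and Kolaczyk [JLK21] estimate the parent by sequential pairwise matching. McGregor and Sengupta [MS24] show that $O(s^{-1}\log n)$ copies determine an $\mathrm{ER}(n,1/2)$ parent exactly if the retention probability satisfies $s=\omega(n^{-1/6}\sqrt{\log n})$. They also show that a worst-case parent needs exponentially many copies. The positive results in both papers rely on alignment.

*Orbit recovery.* Our problem is an instance of estimation under a group action. In fixed dimension, as the noise diverges, the sample complexity is governed by the least degree of invariants that identify the signal [APS18, BBK+23]. Those results are not uniform in the dimension. For cyclic shifts in high dimension, Romanov, Bendory and Ordentlich [RBO21] found a transition in sample complexity at the template-matching threshold, with a lower bound beneath it. This is the closest precedent for our results.

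*Techniques.* The edge-orbit decomposition and the truncation on fixed points are from [WXY23]. Bounding mutual information by a covering follows [YB99], and sample cloning appears in [BBH18]. Counts of many small graphs serve as vertex signatures in [BCL+19, MWXY23]. Simultaneous diagonalization is classical [LRA93] and was used for cyclic shifts in [PWB+19]. Assembling a graph from unique neighborhoods is the method of shotgun assembly [MR19, DJM23].

### B. Contributions

1. **Last matching is sufficient.** Above the last-matching threshold, unlabeled copies permit almost-exact reconstruction under the same condition as labeled ones (Theorem III.1).

2. **A converse below the threshold.** With at most $\theta^{-(2-\epsilon)\log n/\log\log n}$ copies, every estimator has vanishing overlap with the parent (Theorem IV.1).

3. **A matching algorithm.** With $\theta^{-(2+\epsilon)\log n/\log\log n}$ copies, the parent is recovered exactly in time $m^{1+o(1)}$, without aligning any copy (Theorem V.1). As a consequence, we find the asymptotic degree of the invariants needed to identify a generic weighted graph.

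4. **Polynomial time for sparse graphs.** At constant average degree, almost-exact reconstruction takes polynomial time for every fixed retention probability. This includes values below both Otter's threshold and the last-matching threshold (Theorem VI.1).

*Organization.* Section II defines the models and summarizes the results. Sections III–V treat the dense models, Section VI treats sparse graphs, and Section VII lists open problems. The technical estimates are proved in Appendices A–D.

## II. Problem Formulation

Let $\mathcal E_n$ be the set of $N=\binom n2$ vertex pairs of $[n]$. For $x\in\mathbb R^{\mathcal E_n}$ and a permutation $\sigma$, write $x^\sigma_e=x_{\sigma(e)}$. The parent $W$ has i.i.d. entries. The copies $X^1,\dots,X^m$ are generated from independent uniform permutations $\pi_k$ and independent noise variables $\xi^k_e$.

**Gaussian case:** $W_e,\xi_e^k\sim\mathcal N(0,1)$ and $X^k_{\pi_k(e)}=\sqrt\rho\,W_e+\sqrt{1-\rho}\,\xi^k_e$.

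**Erdős–Rényi case:** $W_e\sim\mathrm{Bern}(p)$, $\xi_e^k\sim\mathrm{Bern}(s)$ and $X^k_{\pi_k(e)}=W_e\xi^k_e$.

Up to a relabeling of the parent, these are the models of [AH26], with $m$ allowed to grow. The parameters are known. A bar denotes entrywise standardization to mean zero and variance one, and w.h.p. means with probability $1-o(1)$.

The *dense models* are the Gaussian case and the Erdős–Rényi case with $p\in(0,1)$ fixed. Let $\theta$ be the squared correlation between $W_e$ and $X^k_{\pi_k(e)}$, and let $I_{\rm e}$ be their mutual information. In the two cases, respectively,
$$\theta=\rho,\quad I_{\rm e}=-\tfrac12\log(1-\rho);\qquad\quad \theta=\frac{s(1-p)}{1-ps},\quad I_{\rm e}=ps\log\frac1p+O(s^2).$$
Sections III–V and Appendices B–C concern the dense models and assume that
$$n^{-C}\le\theta\le n^{-c}\quad\text{for some constants } C,c>0. \tag{1}$$
In particular, $I_{\rm e}\asymp\theta$. Set
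$$d_n=\frac{2\log n}{\log\log n}.$$

*Reconstruction.* The overlap of a nonzero estimate $\hat W\in\mathbb R^{\mathcal E_n}$ is
$$\mathrm{ov}(\hat W,W)=\max_\sigma\frac{\langle\hat W^\sigma,\bar W\rangle}{\|\hat W\|\,\|\bar W\|}.$$

- *Exact reconstruction* means that $\min_\sigma\|\hat W^\sigma-\bar W\|_\infty\le1/n$ w.h.p. An Erdős–Rényi parent is then recovered by rounding.
- *Almost-exact reconstruction* means that the overlap tends to $1$ in probability. For an Erdős–Rényi parent, this is equivalent to finding a graph that differs from a relabeling of $W$ in $o(Np)$ pairs.
- *Partial reconstruction is intractable* if, for every estimator and every $\delta>0$, the overlap is at most $\delta$ w.h.p.

We use Fano's inequality in the following form. If an event determined by $(W,\hat W)$ has probability $\beta$ when $W$ and $\hat W$ are drawn independently from their marginals, then its true probability is at most
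$$\frac{I(W;\hat W)+\log2}{\log(1/\beta)}. \tag{2}$$

### A. Summary of results

The last-matching threshold of the dense models is $nI_{\rm e}=2\log n$. Above it, a copy can be aligned almost exactly with the parent (Lemma III.2). Below it, even given the parent, a copy carries at most $NI_{\rm e}\le(1-\Omega(1))\log n!$ nats about its labeling. Fano's inequality then rules out almost-exact alignment for every $m$.

**Table I.** Number of copies for almost-exact reconstruction.

| Model | Regime | Copies |
|---|---|---|
| Gaussian | $n\rho\ge(4+\epsilon)\log n$ | $\omega(1/\rho)$ |
| Gaussian | $n\rho\le(4-\epsilon)\log n$ | $\rho^{-(1+o(1))d_n}$ |
| Erdős–Rényi, $p$ fixed | $nps\log(1/p)\ge(2+\epsilon)\log n$ | $\omega(1/s)$ |
| Erdős–Rényi, $p$ fixed | $nps\log(1/p)\le(2-\epsilon)\log n$ | $s^{-(1+o(1))d_n}$ |
| Erdős–Rényi, $p=\lambda/n$ | $\lambda>1$ and $s>0$ fixed | $n^{O(1)}$, and $n^{\Omega(1)}$ if $\lambda s<1$ |

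## III. Reconstruction above the last-matching threshold

**Theorem III.1.** *Suppose $nI_{\rm e}\ge(2+\epsilon)\log n$ for a fixed $\epsilon>0$. Then almost-exact reconstruction is possible if and only if $m\theta\to\infty$.*

The estimator tries every candidate parent. It uses most of each copy to match that copy to the candidate, and the rest to score the candidate. The matching step rests on the following lemma, proved in Appendix A.

**Lemma III.2.** *Let $(A_e,B_e)_{e\in\mathcal E_n}$ be i.i.d. pairs. Relative to the product of its marginals, let the law of one pair have likelihood ratio $\ell$, relative entropy $J$ and $\chi^2$-divergence $\chi$. Suppose $\chi=O(J)$, $\chi\to0$ and $nJ\ge(2+\epsilon)\log n$. Then w.h.p. every maximizer $\sigma$ of $\prod_e\ell(A_e,B_{\sigma(e)})$ has $n-o(n)$ fixed points.*

*Proof of Theorem III.1.* Suppose $m\theta\to\infty$, and fix a small $\eta>0$.

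Split $X^k$ into two copies $Y^k,Z^k$ that have the same labeling and are independent given $(W,\pi_k)$. In the Gaussian case, take fresh standard Gaussian noise $G$ and standardize
$$\sqrt{1-\eta}\,X^k+\sqrt{\eta(1-\rho)}\,G\qquad\text{and}\qquad\sqrt\eta\,X^k-\sqrt{(1-\eta)(1-\rho)}\,G.$$
In the Erdős–Rényi case, let $s_Z=\eta s$ and $(1-s_Y)(1-s_Z)=1-s$. On each edge of $X^k$, draw independent $\mathrm{Bern}(s_Y)$ and $\mathrm{Bern}(s_Z)$ variables conditioned on not both being zero. In both cases the new parameters satisfy $\theta_Y\sim(1-\eta)\theta$ and $\theta_Z\sim\eta\theta$.

Let $A_e$ be a standardized function of $W_e$ with values in a fixed finite set $\mathcal A$ and with $\mathbb E[A_e\bar W_e]\ge1-\eta$. In the Erdős–Rényi case take $A=\bar W$. The pair $(A_e,Y^k_{\pi_k(e)})$ has $\chi\le2\theta$ by data processing, and $J\ge(1-4\eta)I_{\rm e}$. In the Gaussian case the latter follows from the maximum-entropy bound $J\ge-\frac12\log(1-\mathrm{corr}^2)$. So Lemma III.2 applies to this pair when $\eta$ is small.

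For $w\in\mathcal A^{\mathcal E_n}$ with $\|w\|^2\le(1+\eta)N$, let $\sigma_k(w)$ maximize $\prod_e\ell(w_e,Y^k_{\sigma(e)})$. Let $\hat W$ be a candidate $w$ that maximizes
$$T(w)=\frac1{m\sqrt{\theta_Z}}\sum_k\big\langle w,(\bar Z^k)^{\sigma_k(w)}\big\rangle.$$
Condition on $W$, the permutations and the $Y^k$. The mean of $T(w)$ is then
$$\mu(w)=\frac1m\sum_k\big\langle w,\bar W^{\pi_k^{-1}\sigma_k(w)}\big\rangle\le\max_\sigma\langle w^\sigma,\bar W\rangle.$$
The variables $\bar Z^k_e$ are conditionally independent with variance $O(1)$, and are either Gaussian or bounded by $O(\theta^{-1/2})$. By Bernstein's inequality, $|T(w)-\mu(w)|>\eta N$ has probability $e^{-\Omega(m\theta N)}$. There are only $e^{O(N)}$ candidates, so w.h.p. none deviates this much.

W.h.p. $A$ is a candidate. By Lemma III.2 and Markov's inequality, $\sigma_k(A)$ agrees with $\pi_k$ on $n-o(n)$ vertices for all but $o(m)$ indices $k$. Since $A$ is bounded, Cauchy–Schwarz gives $\mu(A)\ge(1-\eta-o(1))N$. Hence $\mu(\hat W)\ge(1-3\eta-o(1))N$, and the overlap is at least $1-5\eta$ w.h.p. Now let $\eta\to0$ slowly.

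For the converse, suppose $m\theta=O(1)$ along a subsequence, and reveal all the $\pi_k$. Given the data, the $\bar W_e$ are independent and uniformly sub-Gaussian about their conditional means $b_e$. A union bound over $\sigma$ shows that w.h.p.
$$\max_\sigma\langle\hat W^\sigma,\bar W\rangle\le\|\hat W\|\big(\|b\|+O(\sqrt{n\log n})\big).$$
The $b_e$ are i.i.d. with $\mathbb Eb_e^2\le1-\Omega(1)$. Indeed, $\mathbb Eb_e^2=m\rho/(1-\rho+m\rho)$ in the Gaussian case, and in the Erdős–Rényi case a parent edge is absent from all copies with probability $(1-s)^m=\Omega(1)$. So the overlap stays bounded away from $1$. ∎

## IV. Converse below the last-matching threshold

**Theorem IV.1.** *Suppose $nI_{\rm e}\le(2-\epsilon)\log n$ and $m\le\theta^{-(1-\epsilon)d_n}$ for a fixed $\epsilon\in(0,1)$. Then*
$$I(W;X^1,\dots,X^m)\le n^{2-\epsilon+o(1)},$$
*and partial reconstruction is intractable.*

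### A. Expansion of the likelihood ratio

In the Gaussian case, let $\alpha$ range over loopless multigraphs on $[n]$, and let $h_\alpha$ be the corresponding product of normalized Hermite polynomials. In the Erdős–Rényi case, let $\alpha$ range over simple graphs, and let $h_\alpha(x)=\prod_{e\in\alpha}\bar x_e$. Write $|\alpha|$ for the number of edges and $[\alpha]$ for the isomorphism class. The functions
$$g_\alpha=|[\alpha]|^{-1/2}\sum_{\alpha'\in[\alpha]}h_{\alpha'}$$
form an orthonormal basis of the permutation-invariant functions. For a single copy $X$,
$$\mathbb E[g_\alpha(X)\mid W]=\theta^{|\alpha|/2}g_\alpha(W). \tag{3}$$
A multigraph with $k$ edges fits on $2k$ vertices, so the number $a_k$ of classes with $k$ edges satisfies
$$a_k\le\binom{2k^2}{k}\le(2ek)^k. \tag{4}$$

Let $\mathsf Q$ be the law under which $W$ and $X$ are independent, and let $\ell$ be the one-edge likelihood ratio. For a labeling $\pi$, set
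$$L_\pi=\prod_e\ell(W_e,X_{\pi(e)})=\sum_\alpha\theta^{|\alpha|/2}h_\alpha(W)h_{\pi\alpha}(X).$$
Averaging over $\pi$ gives the likelihood ratio of $(W,X)$:
$$L=\sum_{[\alpha]}\theta^{|\alpha|/2}g_\alpha(W)g_\alpha(X).$$
Put $d=\lfloor(1-\epsilon/2)d_n\rfloor$, and let $L_{\le d}$ be the part of this sum with $|\alpha|\le d$. By (4), it has at most $(\log n)^d\le n^{2-\epsilon}$ terms for large $n$.

### B. Compression of the parent

A converse for weak detection says that $L$ is close to $1$. Here we need a much finer statement, proved in Appendix B.

**Proposition IV.2.** *Suppose $nI_{\rm e}\le(2-\epsilon)\log n$. For large $n$, there is a decomposition $L=L'+L''$ into nonnegative functions such that*

(a) $\mathbb E_{\mathsf Q}(L'-L_{\le d})^2\le n^2\theta^d$;

(b) $\mathbb E_{\mathsf Q}(\frac12-L_{\le d})_+^2\le\theta^d$;

(c) $\mathbb E_{\mathsf Q}L''\le e^{-n}$ *and* $\mathbb E_{\mathsf Q}[L''\log L'']\le e^{-n}$.

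*Proof of Theorem IV.1.* Let $\eta=\theta^d$. Let $V$ be the list of the values $g_\alpha(W)$, $1\le|\alpha|\le d$, each rounded to a multiple of $\eta$. Since $\mathbb Eg_\alpha(W)^2=1$, each entry has entropy $\log(1/\eta)+O(1)=O(\log^2n)$ at most. So the entropy of $V$ satisfies $\mathsf H(V)\le n^{2-\epsilon+o(1)}$.

Let $\hat L$ be $L_{\le d}$ with the rounded values substituted, and let $b=\max(\hat L,\frac12)$. This is a function of $(V,X)$. Since $\|\hat L-L_{\le d}\|_2\le\eta$, parts (a) and (b) give $\mathbb E_{\mathsf Q}(L'-b)^2=O(n^2\theta^d)$.

Let $\mathsf P_W$ be the law of one copy given $W$. Let $\mathsf R_V$ be the law whose density, relative to the marginal law of $X$, is proportional to $b+\eta$. The function $\Psi(x,y)=x\log(x/y)-x+y$ is convex and homogeneous, hence subadditive, and $\Psi(x,y)\le(x-y)^2/y$. Applying $\log z\le z-1$ to the normalizing constant of $\mathsf R_V$, and then using (c), we obtain
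$$\begin{aligned}\mathbb E\,\mathrm{KL}(\mathsf P_W\|\mathsf R_V)&\le\mathbb E_{\mathsf Q}\Psi(L,b+\eta)\le\mathbb E_{\mathsf Q}\Psi(L',b)+\mathbb E_{\mathsf Q}\Psi(L'',\eta)\\&\le2\,\mathbb E_{\mathsf Q}(L'-b)^2+e^{-n}\big(1+\log\tfrac1\eta\big)+\eta=O(n^2\theta^d).\end{aligned}$$
The copies are i.i.d. given $W$, and $m\theta^d=n^{-\omega(1)}$. Therefore
$$I(W;X^1,\dots,X^m)\le\mathsf H(V)+m\,\mathbb E\,\mathrm{KL}(\mathsf P_W\|\mathsf R_V)\le n^{2-\epsilon+o(1)}.$$

Finally, fix $\delta>0$. The entries of $\bar W$ are sub-Gaussian. So if $\hat W$ were independent of $W$, the event $\max_\sigma\langle\hat W^\sigma,\bar W\rangle\ge\delta n\|\hat W\|$ would have probability at most $n!\,e^{-\Omega(n^2)}$. By (2), its true probability is $o(1)$. ∎

## V. Reconstruction without alignment

**Theorem V.1.** *Suppose $m\ge\theta^{-(1+\epsilon)d_n}$ for a fixed $\epsilon\in(0,1)$. Then a randomized algorithm achieves exact reconstruction using $m^{1+o(1)}$ arithmetic operations.*

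The idea is to attach to each vertex slightly more than $n$ rooted subgraph counts. These cannot be estimated one vertex at a time. However, their products summed over all vertices are invariants, so they can be estimated without labels.

### A. Vertex features

Let $t=\lceil d_n/\log d_n\rceil$ and $j=\lceil\sqrt{\log d_n}\rceil$, and fix $\gamma>0$. A *template* is a graph consisting of a root and $t$ further vertices placed on a circle, subject to these rules:

- The root is adjacent to all other vertices.
- Pairs at circular distance at most $j$ are edges, and pairs at circular distance in $(j,2j]$ are not.
- Exactly $\lceil\gamma d_n/2\rceil$ of the remaining pairs are edges.

Each template has $(\gamma/2+o(1))d_n$ edges. The number of labeled templates is
$$D=\binom{\binom t2-2jt}{\lceil\gamma d_n/2\rceil}=n^{\gamma+o(1)}.$$
Also $t=o(d_n)$ and $t^t=n^{o(1)}$.

Write $(n)_t$ for the falling factorial. Define an $n\times D$ matrix $F=F_\gamma$ by
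$$F_{vH}=\big(D\,(n-1)_t\big)^{-1/2}\sum_\phi\prod_{e\in H}\bar W_{\phi(e)},$$
where $\phi$ ranges over injections of the vertices of $H$ into $[n]$ that send the root to $v$. The next result is proved in Appendix C.

**Proposition V.2.** *There is a deterministic $\kappa\in[1,t!]$ such that w.h.p. the entries of $FF^\top-\kappa I$ are uniformly $o(1)$. If $\gamma>1$, then w.h.p. $\|FF^\top-\kappa I\|_{\rm op}=o(1)$.*

### B. The algorithm

*Proof of Theorem V.1.* Let $F=F_{1+\epsilon/4}$ and $F'=F_{\epsilon/4}$. Draw a standard Gaussian vector $\zeta$, and put $\Lambda=\mathrm{diag}(F'\zeta)$. By Proposition V.2, w.h.p. the eigenvalues of $FF^\top$ lie in $[\frac12,n]$, and the rows of $F'$ have norm $n^{o(1)}$ and mutual distances at least $1$. Hence w.h.p. $\|\Lambda\|_{\rm op}\le n$ and the diagonal entries of $\Lambda$ are $n^{-3}$-separated.

View $\bar W$ as a symmetric matrix with zero diagonal, and set
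$$M_0=F^\top F,\qquad M_1=F^\top\Lambda F,\qquad M_2=F^\top\bar WF,\qquad M_3=F^\top\mathbf 1.$$

*Estimation.* Condition on $\zeta$, which w.h.p. has $\|\zeta\|\le n$. Each entry $\Phi$ of each $M_i$ is an invariant polynomial in $\bar W$ of degree at most $(1+\epsilon/2)d_n$. It is a sum of $n^{O(t)}$ monomials in which every variable has degree at most three. So $\mathbb E\Phi^2\le n^{O(t)}e^{O(d_n)}=n^{O(t)}$.

Expand $\Phi=\sum c_\alpha g_\alpha(W)$, and define $\hat\Phi(X)=\sum c_\alpha\theta^{-|\alpha|/2}g_\alpha(X)$. By (3), this is unbiased given $W$. By orthonormality, its average over the $m$ copies has mean squared error at most
$$\frac{\theta^{-(1+\epsilon/2)d_n}\,\mathbb E\Phi^2}{m}\le\theta^{\epsilon d_n/2}n^{O(t)}=n^{-\omega(1)}.$$
Thus w.h.p. we obtain estimates $\hat M_i$ with errors of norm $n^{-\omega(1)}$. The map $\Phi\mapsto\hat\Phi$ acts on a monomial one edge at a time, so the total cost is $mn^{O(t)}=m^{1+o(1)}$.

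*Decoding.* Write $\approx$ for equality up to an error of norm $n^{-\omega(1)}$. Let the columns of $U$ be the top $n$ unit eigenvectors of $\hat M_0$, each divided by the square root of its eigenvalue. Then $\|U\|_{\rm op}\le2$ and $U^\top\hat M_0U=I$. So the square matrix $FU$ satisfies $(FU)^\top FU\approx I$, and $FU\approx O$ for an orthogonal matrix $O$. Consequently
$$U^\top\hat M_1U\approx O^\top\Lambda O,\qquad U^\top\hat M_2U\approx O^\top\bar WO,\qquad U^\top\hat M_3\approx O^\top\mathbf 1.$$

By the eigenvalue separation and the Davis–Kahan theorem, the unit eigenvectors of $U^\top\hat M_1U$ are, in some order, $o_v\approx\pm O^\top e_v$ for $v\in[n]$. Choose each sign so that $\langle o_v,U^\top\hat M_3\rangle>0$. Then
$$\hat W_{uv}:=o_u^\top U^\top\hat M_2U\,o_v\approx\bar W_{uv}.$$
Decoding takes time polynomial in $n$. ∎

**Corollary V.3.** *The least $d$ such that the invariant polynomials of degree at most $d$ determine a generic real weighted graph on $n$ vertices, up to relabeling, is $(2+o(1))\log n/\log\log n$.*

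*Proof.* The conditions that $F$ has rank $n$ and that $\Lambda$ has distinct diagonal entries are Zariski open. By the proof above, they hold for some weighted graph and some $\zeta$. Fix this $\zeta$, let $W$ satisfy the conditions, and let $W'$ have the same $M_0,\dots,M_3$. With exact inputs, $F(W')U$ is orthogonal too, so the decoder outputs a relabeling of both $W$ and $W'$.

Conversely, by (4) the invariants of degree at most $(1-\epsilon)d_n$ span a space of dimension less than $N$. Their generic level sets therefore have positive dimension. ∎

## VI. Reconstruction of sparse Erdős–Rényi graphs

**Theorem VI.1.** *Let $p=\lambda/n$, with $\lambda>1$ and $s\in(0,1]$ fixed.*

(i) *There is a constant $C=C(\lambda)$ such that $m=\lceil n^{C\log(2/s)}\rceil$ copies suffice for almost-exact reconstruction in time $mn^C$.*

(ii) *If $\lambda s<1$, there is a constant $c>0$ such that almost-exact reconstruction from $n^c$ copies is impossible.*

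The condition $\lambda s<1$ is the limit as $m\to\infty$ of the condition under which [VM25] shows partial alignment to be intractable. The theorem is proved in Appendix D. The algorithm learns the exact counts of all connected subgraphs with $O(\log n)$ edges and assembles the parent from them.

## VII. Discussion

Last matching does not give the sharp alignment threshold for a fixed number $m\ge3$ of Gaussian graphs [AH26]. Theorems III.1, IV.1 and V.1 show that it does locate the transition for reconstruction in the dense models, and they determine the cost on both sides. Several questions remain.

**Open problem 1:** Our results do not cover $p=n^{-a}$ with $0<a<1$. A heuristic count of the small subgraphs that occur in the parent suggests replacing $d_n$ by $\frac{2-a}{1-a}\cdot\frac{\log n}{\log\log n}$.

**Open problem 2:** The estimator of Theorem III.1 takes exponential time. Under (1), can any algorithm be substantially faster than that of Theorem V.1?

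**Open problem 3:** Determine the optimal exponent in Theorem VI.1, and whether exact reconstruction is possible there in polynomial time.

## Appendix A. Common tools

Use the notation of Lemma III.2. Let $\mathsf P$ be the joint law, $\mathsf Q$ the product law, and $\ell_e=\ell(A_e,B_e)$. Assume $\chi\le1$.

**Lemma A.1.** (a) *For fixed $\eta>0$, any $\Gamma\ge\chi$ and any $E\subseteq\mathcal E_n$,*
$$\mathsf P\Big(\Big|\sum_{e\in E}\log\ell_e-|E|J\Big|>\eta n^2\Gamma\Big)\le2e^{-\Omega(n^2\Gamma)}.$$

(b) *If $S$ is the set of fixed points of $\sigma$, then*
$$\mathbb E_{\mathsf Q}\prod_{e\not\subseteq S}\ell_e\,\ell(A_e,B_{\sigma(e)})\le\exp(n\chi+n^2\chi^2).$$

*Proof.* For $|\tau|\le\frac12$, Taylor's theorem gives
$$x^{1+\tau}\le x+\tau x\log x+\tfrac12\tau^2x\log^2x\cdot\max(x^{1/2},x^{-1/2})\le x+\tau x\log x+C\tau^2(x-1)^2.$$
Hence $\mathbb E_{\mathsf P}\ell^\tau=\mathbb E_{\mathsf Q}\ell^{1+\tau}\le\exp(\tau J+C\tau^2\chi)$. Chernoff's bound with a small constant $|\tau|$ proves (a).

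For (b), distinct edge orbits of $\sigma$ contribute independent factors. Let $T$ be the integral operator with kernel $\ell$. One eigenvalue of $TT^*$ is $1$, and the others are nonnegative with sum $\chi$. So an orbit of length $r$ contributes $\operatorname{tr}(TT^*)^r\le1+\chi^r$. At most $n/2$ orbits of length one lie outside $S$, since each is a transposition of $\sigma$. ∎

*Proof of Lemma III.2.* Fix $\delta,\eta>0$. If $|S|=n-i$, then at least $i(n-1)/2$ pairs are not contained in $S$. Apply Lemma A.1(a) with $\Gamma\asymp J$, and take a union bound over the $2^n$ sets $S$. W.h.p.,
$$\sum_{e\not\subseteq S}\log\ell_e\ge(1-\eta)\,inJ/2\qquad\text{whenever } i\ge\delta n.$$
A maximizer with fixed set $S$ satisfies $\prod_{e\not\subseteq S}\ell(A_e,B_{\sigma(e)})\ge\prod_{e\not\subseteq S}\ell_e$. The $\mathsf P$-expectation of the left side is bounded in Lemma A.1(b). At most $n^i$ permutations move exactly $i$ vertices. By Markov's inequality, the probability that a maximizer moves at least $\delta n$ vertices is at most
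$$o(1)+\sum_{i\ge\delta n}n^i\exp\big(-(1-\eta)inJ/2+n\chi+n^2\chi^2\big).$$
Since $n\chi+n^2\chi^2=o(n^2J)$, this is $o(1)$ for small $\eta$. ∎

## Appendix B. Proof of Proposition IV.2

Here $\theta\le C_0\log n/n$ for a constant $C_0\ge1$, and $\chi\le2\theta$. By (1), $\theta^d=e^{-o(\log^2n)}$.

### A. High moments

**Lemma B.1.** *With $r=2\lceil\log n\rceil$,*
$$\sum_{[\alpha]:\,1\le|\alpha|\le d}\theta^{|\alpha|/2}\|g_\alpha(W)\|_r\|g_\alpha(X)\|_r\le n^{-1/3}.$$

*Proof.* In the Gaussian case, hypercontractivity gives $\|g_\alpha\|_r\le r^{|\alpha|/2}$. By (4), the sum is at most $\sum_{k\ge1}(2edr\sqrt\theta)^k\le n^{-1/2+o(1)}$.

In the Erdős–Rényi case, let $\alpha$ have $k\le d$ edges and $v$ non-isolated vertices. Then
$$|g_\alpha(x)|\le2n^{-v/2}\Big|\sum_\phi\prod_{e\in\alpha}\bar x_{\phi(e)}\Big|,$$
where $\phi$ ranges over injections of these vertices into $[n]$.

Let $Y_e$ be i.i.d. centered variables with $|\mathbb EY_e^l|\le\beta^l\nu$ for all $l\ge2$, where $\nu\le1$. Expand the $r$th moment of $\sum_\phi\prod_{e\in\alpha}Y_{\phi(e)}$. An $r$-tuple of injections contributes only if no edge is covered exactly once. Its union then has $y\le rv/2$ vertices and at least $y/2$ edges. At most $(rv)^{rv}n^y$ tuples have a union with $y$ vertices. Summing over $y$ gives
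$$n^{-v/2}\Big\|\sum_\phi\prod_{e\in\alpha}Y_{\phi(e)}\Big\|_r\le\beta^k(2rv)^v\max(n^{-1},\sqrt\nu)^{v/2}.$$

Apply this to $Y=\bar W$ with $\nu=1$, and to $Y=\sqrt\theta\bar X$ with $\nu=ps=O(\log n/n)$. In both cases $\beta=O(1)$, so $\beta^k=n^{o(1)}$. The term of $[\alpha]$ is therefore at most $n^{-v(1/4-o(1))}$, uniformly in $\alpha$. The number of classes with $v$ non-isolated vertices and at most $d$ edges is at most $\min(2^{v^2},n^2)\le n^{2v/\sqrt{\log n}}$. Summing over $v\ge2$ gives $n^{-1/2+o(1)}$. ∎

By independence under $\mathsf Q$, the lemma gives $\|L_{\le d}-1\|_r\le n^{-1/3}$. Hence
$$\mathbb E_{\mathsf Q}(\tfrac12-L_{\le d})_+^2\le\mathbb E_{\mathsf Q}\big(2|L_{\le d}-1|\big)^r=e^{-\Omega(\log^2n)},$$
which proves (b). Let $\mathsf P$ be the law of $(W,X)$ with the identity labeling. The lemma and Cauchy–Schwarz also give $\|L_{\le d}\|_{L^2(\mathsf P)}\le2$.

### B. Truncation

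Put $\delta=1/(8C_0)$. Let $\mathcal G_\pi$ be the event that
$$\prod_{e\subseteq S}\ell(W_e,X_{\pi(e)})\le n^{(1-\epsilon/4)|S|}\qquad\text{for all } S\subseteq[n]\text{ with }|S|>\delta n.$$
Write $\mathcal G=\mathcal G_{\rm Id}$. We have $\binom{|S|}2I_{\rm e}\le(1-\epsilon/2)|S|\log n$. So Lemma A.1(a) with $\Gamma=2C_0\log n/n$, and a union bound over $S$, give $\mathsf P(\mathcal G^c)=e^{-\Omega(n\log n)}$.

Define $L'=\mathbb E_\pi[L_\pi\mathbf 1_{\mathcal G_\pi}]$ and $L''=L-L'$. Then $\mathbb E_{\mathsf Q}L''=\mathsf P(\mathcal G^c)$. By convexity, Cauchy–Schwarz and $\mathbb E_{\mathsf P}\log^2\ell\le\chi\le1$,
$$\mathbb E_{\mathsf Q}[L''\log L'']\le\mathbb E_{\mathsf P}[\mathbf 1_{\mathcal G^c}\log L_{\rm Id}]\le N\,\mathsf P(\mathcal G^c)^{1/2}.$$
This proves (c).

### C. Second moment

In $L^2(\mathsf Q)$ we have $\langle L,L_{\le d}\rangle=\|L_{\le d}\|^2=\sum_{k\le d}a_k\theta^k$. Therefore
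$$\|L'-L_{\le d}\|^2=\|L'\|^2-\sum_{k\le d}a_k\theta^k+2\,\mathbb E_{\mathsf P}[\mathbf 1_{\mathcal G^c}L_{\le d}]. \tag{5}$$
The last term is at most $4\,\mathsf P(\mathcal G^c)^{1/2}$. Also
$$\|L'\|^2\le\mathbb E_\sigma\mathbb E_{\mathsf Q}[L_{\rm Id}L_\sigma\mathbf 1_{\mathcal G}].$$
Let $S$ be the fixed set of the uniform permutation $\sigma$, and let $f=|S|$. Each value of $f$ has probability at most $1/f!$.

**Case 1: $f>\delta n$.** The factor $\prod_{e\subseteq S}\ell_e$ appears twice in $L_{\rm Id}L_\sigma$. Bound one appearance using $\mathcal G$. The other has mean one and is independent of the remaining factors, which are bounded by Lemma A.1(b). The total contribution is at most
$$\sum_{f>\delta n}\frac{n^{(1-\epsilon/4)f}\,e^{O(\log^2n)}}{f!}=e^{-\Omega(n\log n)}.$$

**Case 2: $f\le\delta n$.** Drop the indicator. By orthonormality, $\mathbb E_{\mathsf Q}[L_{\rm Id}L_\sigma]=Z_\theta(\sigma)$, where $Z_x(\sigma)=\sum_{\alpha:\,\sigma\alpha=\alpha}x^{|\alpha|}$. Factoring over the edge orbits $O$ gives
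$$Z_{2\theta}(\sigma)\le\prod_O\big(1-(2\theta)^{|O|}\big)^{-1}\le\exp\big(2\theta f^2+O(\log^2n)\big).$$
For $3\le f\le\delta n$ we have $f/\log f\le2\delta n/\log n$, so $2\theta f^2\le\frac12f\log f$. Since $\sum_ff^{f/2}/f!<\infty$, it follows that
$$\mathbb E_\sigma[Z_{2\theta}(\sigma)\mathbf 1_{\{f\le\delta n\}}]\le e^{O(\log^2n)}.$$
Thus the terms of $Z_\theta$ with $|\alpha|>\sqrt n$ contribute at most $2^{-\sqrt n}e^{O(\log^2n)}$. By Burnside's lemma, the other terms contribute at most $\sum_{k\le\sqrt n}a_k\theta^k$.

Substitute both cases into (5), and use (4):
$$\|L'-L_{\le d}\|^2\le\sum_{d<k\le\sqrt n}(2ek\theta)^k+e^{-\Omega(\sqrt n)}.$$
Consecutive terms of the sum have ratio $o(1)$, and its first term is at most $n^{2-\epsilon}\theta^d$. This proves (a). ∎

## Appendix C. Proof of Proposition V.2

Let $K=FF^\top$. The root of a template has degree $t$, and every other vertex has degree at most $t-2j$. So embedded templates with different roots have different edge sets. It follows that $\mathbb EK=\kappa I$, where $\kappa\in[1,t!]$ is the average number of automorphisms of a template. Put $\tilde K=K-\kappa I$.

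### A. Mixed moments

Fix an even integer $q$ and vertices $u_i,v_i$, $i\in[q]$. Consider the $2q$ *positions* $(i,+)$ and $(i,-)$, with roots $u_i$ and $v_i$ respectively. A pairing of the positions is *compatible* if paired positions have the same root.

For a pairing, let $z$ be the number of indices $i$ whose two positions are paired with each other. Let $b$ be the number of components of the graph on $[q]$ that joins indices having paired positions. Then
$$q-b\ge(q-z)/2. \tag{6}$$

**Lemma C.1.** *Uniformly in the roots,*
$$\Big|\mathbb E\prod_{i=1}^q\tilde K_{u_iv_i}\Big|\le n^{-2q}+n^{o(1)}\sum_{\text{compatible pairings}}n^{-z/6}D^{\,b-q}.$$

*Proof.* Choose a template $H_i$ for each index and a rooted injection $\phi_c$ for each position $c$. Let $Y_c$ be the product of $\bar W$ over the embedded template at $c$. The expectation equals
$$\big(D\,(n-1)_t\big)^{-q}\sum_{(H_i),(\phi_c)}\mathbb E\prod_i\big(Y_{i,+}Y_{i,-}-\mathbb E[Y_{i,+}Y_{i,-}]\big).$$
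By independence, a term vanishes unless both of the following hold:

- (P1) No edge is covered by exactly one position.
- (P2) Each index shares an edge with some other index.

Let $R$ be the set of roots. Let $\mu(w)$ be the number of positions that use $w$ as a non-root vertex. By (P1), $\mu(w)\ge2$ for every used vertex outside $R$. Call such a vertex *ordinary* if $\mu(w)=2$. Call all other used vertices, including the roots, *special*. Define
$$\Delta=\sum_{w\in R}\mu(w)+\sum_{\text{used }w\notin R}(\mu(w)-2).$$
The sum of $\mu$ over the special vertices is at most $3\Delta$.

Exactly $qt-\Delta/2$ vertices outside $R$ are used. So the number of tuples $(\phi_c)$ with a given $\Delta$ is at most
$$(2q+qt)^{2qt}\,n^{qt-\Delta/2}=n^{qt-\Delta/2+o(1)}.$$
An edge covered more than twice has only special endpoints, and every template edge has a non-root endpoint. So the total multiplicity of such edges is at most $3\Delta t$. Each term is therefore at most $2^q\beta^{3\Delta t}$ in absolute value, where $\beta$ depends only on $q$ and the law of $\bar W_e$. Since $\beta^t=n^{o(1)}$, the terms with $\Delta>6q$ contribute at most $n^{-2q}$ in total.

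Now let $\Delta\le6q$, so that there are at most $8q<j$ special vertices. Each ordinary vertex of a position $c$ lies in exactly one other position. By (P1), two ordinary vertices that are adjacent in $c$ lie in the same other position. The ordinary vertices of $c$ induce a connected graph, because the $j$th power of a cycle stays connected when fewer than $j$ vertices are removed. So they all lie in one position $c^*$.

This defines a pairing that depends only on $(\phi_c)$. Paired positions have the same ordinary vertices and, by (P1), the same edges at those vertices. The pairing has three further properties.

1. It is compatible. The root of $c$ has at least $t-8q>t-2j$ neighbors in $c^*$, so it is the root of $c^*$.
2. Given $(\phi_c)$, only $O(D^b)$ tuples $(H_i)$ contribute. Indeed, the template at $c$ determines the template at $c^*$ except on the $O(1)$ pairs of special vertices.
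3. It satisfies $z\le3\Delta$. If $(i,+)^*=(i,-)$, the edge provided by (P2) has no ordinary endpoint. So a position of $i$ uses a special vertex as a non-root vertex.

Thus the terms with a given pairing contribute at most $n^{-z/6+o(1)}D^{b-q}$. ∎

### B. Conclusion of the proof

Take $(u_i,v_i)=(u,v)$ for all $i$. By Lemma C.1 and (6),
$$\mathbb E\tilde K_{uv}^q\le n^{o(1)}\max(n^{-1/6},D^{-1/2})^q.$$
For large fixed $q$, Markov's inequality and a union bound over $(u,v)$ prove the entrywise claim.

Now let $\gamma>1$. To compute $\mathbb E\operatorname{tr}\tilde K^q$, take $v_i=u_{i+1}$ cyclically and sum over $u_1,\dots,u_q$. A given pairing forces equalities among these variables. If it leaves $a$ of them free, it is compatible with $n^a$ sequences.

Draw a cycle of length $2q$ whose vertices are alternately the variables $u_i$ and the indices $i$, and whose edges are the positions. Identifying paired edges gives a connected graph with $a+b$ vertices and $q$ edges. Hence $a+b\le q+1$, and by (6),
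$$n^aD^{b-q}\le n\,(n/D)^{q-b}\le n\,(n/D)^{(q-z)/2}.$$
Therefore
$$\mathbb E\operatorname{tr}\tilde K^q\le n^{1+o(1)}\max\big(n^{-1/6},(n/D)^{1/2}\big)^q.$$
For large fixed $q$ this is $o(1)$, so $\|\tilde K\|_{\rm op}\to0$ in probability. ∎

## Appendix D. Proof of Theorem VI.1

### A. Unique neighborhoods of logarithmic size

Let $B_r(v)$ be the subgraph of $W$, rooted at $v$, formed by the edges with an endpoint at distance less than $r$ from $v$. The *branches* of a rooted tree are the components left after deleting its root. Put $r_0=\lfloor\sqrt{\log\log n}\rfloor$ and $k_1=\lceil C_1\log n\rceil$.

Call $v$ *core-like* if $B_{r_0}(v)$ is a tree in which at least two branches reach depth $r_0$. Call $v$ an *anchor* if, for some $r\ge r_0$:

- $B_r(v)$ is a tree with at most $k_1$ vertices in which at least two branches reach depth $r$, and
- no other vertex $u$ has $B_r(u)\cong B_r(v)$.

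**Lemma D.1.** *For a suitable $C_1=C_1(\lambda)\ge1$, the probability that a given vertex is core-like but not an anchor is $o(1)$.*

*Proof.* Let $r_1=\lceil2\log_\lambda\log n\rceil$. The ball $B_{3r_1}(v)$ has polylogarithmic expected size. So it can be coupled to agree w.h.p. with the first $3r_1$ generations of a Poisson$(\lambda)$ Galton–Watson tree $T$. A finite branch reaches depth $r_0$ with probability $o(1)$, so it suffices to consider the event that $T$ has at least two infinite branches.

Write $Z_i$ for the generation sizes, $T_x$ for the descendant tree of $x$, and $T|_h$ for the truncation at depth $h$. Let $P_h(\tau)$ be the probability that $T|_h\cong\tau$. If $\tau$ has $|\tau|$ vertices, of which $\iota$ have depth less than $h$, then
$$P_h(\tau)=\frac{\lambda^{|\tau|-1}e^{-\lambda\iota}}{|\mathrm{Aut}(\tau)|}\le\prod_{x\text{ child of the root}}\lambda P_{h-1}(\tau_x). \tag{7}$$
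The type of $T|_h$ determines how many vertices at depth $h-1$ have $0,1,\dots,11$ children. Given $T|_{h-1}$, these counts come from a multinomial law with 13 cells. Hence, when $Z_{h-1}\ge1$,
$$\Pr\big(T|_h\cong\tau\ \big|\ T|_{h-1}\big)=O(Z_{h-1}^{-6})\qquad\text{for every }\tau. \tag{8}$$
In particular $P_h(T|_h)\to0$ almost surely on survival. By Fatou's lemma, we can fix $h$ with
$$\mathbb E[-\log P_h(T|_h)]>3+\tfrac{2\lambda}{\lambda-1}\log\lambda.$$

Let $g$ be the first generation with $Z_g\ge\log n$, and put $r=g+h$. By the Kesten–Stigum theorem, $Z_i/\lambda^i$ has a positive finite limit on survival, and the same holds in each infinite branch. So, for $C_1$ large, the following hold on survival outside an event of probability $o(1)$:

- $r_0\le r\le r_1$.
- The trees $T|_g$, $T|_r$ and $T|_{2r+1}$ have at most $\frac{2\lambda}{\lambda-1}Z_g$, $k_1$ and $\log^3n$ vertices, respectively.
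- Each infinite branch has at least $(\log n)^{2/3}$ vertices at depth $r-1$.

*Distant vertices.* Iterating (7) $g$ times and applying the law of large numbers given $T|_g$, we obtain w.h.p.
$$-\log P_r(T|_r)\ge\sum_{x\text{ at depth }g}\big(-\log P_h(T_x|_h)\big)-\tfrac{2\lambda}{\lambda-1}Z_g\log\lambda\ge2\log n.$$
The radius $r$ is a stopping time for the exploration of $W$ from $v$. So, given $B_r(v)\cong\tau$, the pairs of vertices outside this ball are still independent. A given $u$ has a ball isomorphic to $\tau$ and vertex-disjoint from $B_r(v)$ with probability at most
$$\frac{n^{|\tau|-1}}{|\mathrm{Aut}(\tau)|}\Big(\frac\lambda n\Big)^{|\tau|-1}\Big(1-\frac\lambda n\Big)^{\iota(n-2|\tau|)}=(1+o(1))P_r(\tau)=O(n^{-2}).$$
So w.h.p. there is no such $u$.

*Nearby vertices.* Suppose $u$ is at depth $i\in[1,2r]$ and $B_r(u)\cong B_r(v)$. Only one branch at $u$ leads toward $v$. So for some infinite branch $T_x$ at $v$ and some child $y$ of $u$, we have $T_y|_{r-1}\cong T_x|_{r-1}$.

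Condition on $T|_{i+r-1}$, which determines $r$, $T_x|_{r-1}$ and $T_y|_{r-2}$. The isomorphism requires generation $r-2$ of $T_y$ to have at least $(\log n)^{2/3}$ vertices. By (8), it then has conditional probability $O(\log^{-4}n)$. There are at most $Z_1\log^3n$ pairs $(x,y)$ in total, so w.h.p. no such $u$ exists. Hence $v$ is an anchor. ∎

### B. Proof of part (i)

*Step 1: few small subgraphs.* Let $\log n\le i=O(\log n)$. The expected number of subtrees of $W$ with at most $i$ vertices is at most $2n(e\lambda)^i$. Given such a subtree, the number of further edges meeting it is dominated by $\mathrm{Bin}(in,\lambda/n)$. So for a constant $C_2(\lambda)$, w.h.p. every connected set of at most $i$ vertices meets at most $C_2i$ edges.

Apply this with $i=2k_1$, and put $k_2=\lceil2C_2k_1\rceil$. Applying it again with $i=k_2+1$, and choosing first a spanning tree and then the other edges, shows that w.h.p. $W$ has $n^{O(1)}$ connected subgraphs with at most $k_2$ edges.

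*Step 2: exact counts.* For a connected graph $G$ with at most $k_2$ edges, let $N_G$ count the subgraphs isomorphic to $G$. Given $W$, the statistic $s^{-|E(G)|}N_G(X^k)$ has mean $N_G(W)$ and is at most $s^{-k_2}n^{O(1)}$. It vanishes if $N_G(W)=0$. By Hoeffding's inequality, rounding its average over $s^{-2k_2}n^{O(1)}$ copies gives every $N_G(W)$ exactly, w.h.p.

Each copy is processed in polynomial time, because a canonical form of a graph on $k$ vertices can be computed in time $\exp(k^{1/2+o(1)})$ [BL83].

*Step 3: neighborhoods.* A *marked subgraph* is a connected subgraph $H$ with at most $2k_1$ vertices, up to two roots, and a set of marked vertices. Call it *closed* if every edge of $W$ meeting a marked vertex belongs to $H$. Apply inclusion–exclusion to the edges that violate this condition. The number of closed marked subgraphs of the type of $H$ equals
$$\sum_G(-1)^{|E(G)|-|E(H)|}\,N_G(W)\,\nu(H,G).$$
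Here $\nu(H,G)$ counts the marked subgraphs of $G$ of that type for which every other edge of $G$ meets a marked vertex. By Step 1, only connected $G$ with at most $k_2$ edges contribute. Each has $2^{O(k_2)}=n^{O(1)}$ marked subgraphs, so all these numbers can be computed in polynomial time.

A ball $B_r(v)$, with the vertices at distance less than $r$ marked, is closed. Conversely, every closed marked subgraph of that type is the $r$-ball of its root. The same holds for the union of two balls with adjacent roots, and for components. We therefore know the number of vertices with any given ball of at most $k_1$ vertices, the number of edges with any given pair of such balls, and all small components.

*Step 4: assembly.* Name each anchor by its least admissible radius and the type of that ball. Distinct anchors have distinct names, and Step 3 gives the list of names. Output the graph consisting of:

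- the anchors and the edges between them;
- at each anchor, the branches of its ball with fewer than $r_0$ vertices;
- the components of $W$ with fewer than $r_0$ vertices.

The small branches are pendant trees of $W$. They contain no anchor, and hence are disjoint from one another. So the output, padded with isolated vertices, is isomorphic to a subgraph of $W$.

It remains to count the missing edges. In the local limit, the two sides of an edge are independent Galton–Watson trees. If both are finite, the edge lies in a finite component. If both are infinite, each endpoint has at least two infinite branches. Otherwise the edge almost surely lies in a finite tree hanging from a vertex with at least two infinite branches.

So for each $\eta>0$ there is a constant $R$ such that all but at most $\eta n$ edges, in expectation, are of one of three kinds. They join two core-like vertices, or lie in a component of size at most $R$, or lie in a pendant tree of size at most $R$ at a core-like vertex. By Lemma D.1, w.h.p. only $o(n)$ core-like vertices fail to be anchors, and only $o(n)$ edges lie within distance $R$ of them. Since $\eta$ is arbitrary, the output misses $o(n)$ edges w.h.p. ∎

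### C. Proof of part (ii)

A copy is uniformly labeled, so it carries information about $W$ only through its isomorphism class. Describe this class by the number of components of each tree type with at most $\frac12\log_4n$ vertices, followed by a list of all remaining edges. There are at most $\sqrt n$ such types.

Since $\lambda s<1$, component sizes have exponential tails, and the expected number of edges in components with cycles is $O(1)$. So the expected length of the list is $n^{1-\Omega(1)}$. The class therefore has entropy at most $n^{1-c}$ for some $c>0$, and $m\le n^c$ implies $I(W;\hat W)\le n$.

Since $\lambda>1$, w.h.p. the giant component of $W$ has at least $2c'n$ more edges than vertices, for some $c'>0$. Suppose $\hat W$ is an almost-exact reconstruction, taken to be a graph. Then w.h.p. $\hat W$ has at most $\lambda n$ edges, and some subgraph of $\hat W$ with at least $c'n$ more edges than vertices embeds in $W$.

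If $\hat W$ and $W$ were independent, a union bound would give this event probability at most $(2\lambda)^{\lambda n}n^{-c'n}$. By (2), its true probability is $O(1/\log n)$, a contradiction. ∎
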